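\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\begin{center}
{\LARGE\bf Ahlfors' inequality and the second main theorem in higher dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.3cm}\hrule\vspace*{0.8cm}

\begin{center}{\bf Abstract}\end{center}

\begin{center}
On a compact complex manifold, a second main theorem for entire curves is equivalent to an Ahlfors inequality, with islands and with the same constants, for all holomorphic curves with boundary. This extends the theory of covering surfaces to hyperplanes of $\PP^n$ and to divisors of simple abelian varieties.
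\end{center}

\section{Introduction}

Ahlfors \cite{Ahlfors} derived Nevanlinna's second main theorem from an inequality about a single compact piece of curve, with no base point and no exceptional radii. Call \emph{curve with boundary} a smooth map $f$, holomorphic in the interior, from a compact connected Riemann surface $\Sigma$ to a Hermitian manifold. The boundary of $\Sigma$ may be empty. Write $A(f)$ for the area and $L(f)$ for the boundary length, both with multiplicity, and put $\chi_-(\Sigma)=\max(0,-\chi(\Sigma))$.

\begin{Theo}[Ahlfors]
Give $\PP^1$ area $1$ and fix $q$ discs with disjoint closures. There is $h>0$ such that every nonconstant curve with boundary $f:\Sigma\to\PP^1$ satisfies
$$(q-2)A(f)\le n(f)+\chi_-(\Sigma)+hL(f).$$
Here $n(f)$ is the number of islands, that is, of components of the preimages of the discs whose closure does not meet $\partial\Sigma$.
\end{Theo}

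In higher dimension a curve no longer covers its target, and value distribution theory has been developed in Nevanlinna's integrated form (see \cite{NW}). Our aim is to show that this form always implies the geometric one.

Inequalities of Ahlfors type were known for compact hyperbolic targets. They are due to Demailly \cite{Demailly} for closed curves, to Duval \cite{Duval} and Kleiner \cite{Kleiner} for discs, and to Saleur \cite{Saleur} in general; see \cite{DNV,GZ} for recent work. In that setting there is no entire curve. For arbitrary targets, the closest result is Duval's theorem \cite{Duval}: if an Ahlfors current charges a compact set, some entire curve meets this set. McQuillan \cite{McQuillan} complements it for surfaces. Duval's theorem locates an entire curve, but does not control its Nevanlinna functions, and such control is what we need. In dimension one, Bergweiler \cite{Bergweiler} deduced the qualitative five islands theorem from Nevanlinna's theory by rescaling. To our knowledge, the theorem and corollaries below are new in dimension at least two.

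Fix a compact complex manifold $X$, a Hermitian form $\omega$, a continuous real $(1,1)$-form $\theta$, and a truncation level $\kappa\in\{1,2,\dots,\infty\}$. Fix also $q\ge0$ effective divisors $D_j$, defined by sections $s_j$ of Hermitian line bundles. We assume that \emph{each $D_j$ has nonnegative degree on the rational curves it contains}. This holds when $D_j$ is nef.

Let $f$ be a curve with boundary. If $f(\Sigma)\not\subset D_j$, a \emph{$\delta$-island} over $D_j$ is a component of $\{|s_j\circ f|<\delta\}$ whose closure does not meet $\partial\Sigma$. Its multiplicity is the number of zeros of $s_j\circ f$ in it, counted with their orders. Put
$$n_\delta(f)=\sum_{j\,:\,f(\Sigma)\not\subset D_j}\ \ \sum_{\delta\text{-islands }I\text{ over }D_j}\min(\kappa,\text{multiplicity of }I).$$
For a nonconstant entire curve $g:\C\to X$, put
$$n(t)=\sum_{j\,:\,g(\C)\not\subset D_j}\ \sum_{|z|<t}\min(\kappa,\ord_z s_j\circ g),$$
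$$N(r)=\int_1^r n(t)\frac{dt}t,\qquad T_\theta(r)=\int_1^r\Big(\int_{|z|<t}g^*\theta\Big)\frac{dt}t,\qquad T=T_\omega .$$

\begin{Theo}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] For every nonconstant entire curve and every $\eta>0$, the inequality
$$T_\theta(r)\le N(r)+\eta T(r)$$
holds on a set of radii of infinite logarithmic measure.
\item[(b)] For every $\eps>0$ there are $\delta,h>0$ such that every curve with boundary $f:\Sigma\to X$ satisfies
$$\int_\Sigma f^*\theta\le n_\delta(f)+\eps A(f)+h\big(L(f)+\chi_-(\Sigma)\big).$$
\end{enumerate}
When they hold, every nonconstant entire curve also satisfies the non-integrated inequality $\int_{|z|<r}g^*\theta\le n(r)+\eta\int_{|z|<r}g^*\omega$ outside a set of finite logarithmic measure, for every $\eta>0$.
\end{Theo}

If $X$ is hyperbolic, (a) is vacuous. Taking $q=0$ and $\theta=\omega$, we recover Saleur's inequality, without its explicit constants. The first new case is that of hyperplanes.

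\begin{Coro}
Let $H_1,\dots,H_q$ be hyperplanes of $\PP^n$ in general position, give lines area $1$, and take $\kappa=n$. For every $\eps>0$ there are $\delta,h>0$ such that every curve with boundary satisfies
$$(q-2n-\eps)A(f)\le n_\delta(f)+h\big(L(f)+\chi_-(\Sigma)\big).$$
\end{Coro}

We check (a) for $\theta=(q-2n)\omega$. Nochka's theorem \cite{Nochka,NW} concerns a linearly nondegenerate entire curve of $\PP^l$ and $q'$ hyperplanes, any $m+1$ of which have empty intersection. For each $\eta>0$ it gives $(q'-2m+l-1)T\le N+\eta T$ outside a set of finite measure, with truncation level $l$. Suppose that $g$ spans a subspace of dimension $l\ge1$ lying in exactly $e$ of the $H_j$. Apply the theorem in this subspace with $q'=q-e$ and $m=n-e$. The coefficient is $q-2n+e+l-1\ge q-2n$, as required.

The constant $2n$ is optimal. Indeed, the line joining the points $H_1\cap\dots\cap H_n$ and $H_{n+1}\cap\dots\cap H_{2n}$ carries an exponential curve omitting $2n$ hyperplanes.

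\begin{Coro}
Let $D$ be a reduced effective divisor of a simple abelian variety, let $\theta$ be a Chern form of $\mathcal O(D)$, and take $\kappa=1$. Then (b) holds.
\end{Coro}

Here every nonconstant entire curve is Zariski dense, by the Bloch--Ochiai theorem \cite{NW}. For Zariski dense curves, Yamanoi \cite{Yamanoi} proved the inequality of (a), with $\kappa=1$, outside a set of finite measure.

The case $q=0$ concerns currents. An \emph{Ahlfors current} is a limit of currents $f_{k*}[\Sigma_k]/A(f_k)$ with $L(f_k)+\chi_-(\Sigma_k)=o(A(f_k))$. A \emph{Nevanlinna current} of an entire curve is a closed current obtained as a limit of the functionals $\theta\mapsto T_\theta(r)/T(r)$ along radii tending to infinity.

\begin{Coro}
Let $S$ be an Ahlfors current and let $\lambda<S(\theta)$. Then some nonconstant entire curve satisfies $T_\theta(r)>\lambda T(r)$ outside a set of finite logarithmic measure. Hence every Ahlfors current lies in the closed convex hull of the Nevanlinna currents of entire curves.
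\end{Coro}

Indeed (b) fails for $\theta-\lambda\omega$, so (a) fails too. The second assertion follows from the Hahn--Banach theorem, since the radii in \eqref{LA} below give closed currents.

Exceptional sets are also allowed. Suppose that (a) is known only for curves not contained in a closed set $Z$, as in the conjectures of Griffiths and Vojta. Let $0\le\psi\le1$ be continuous and equal to $1$ on $Z$, and let $C\ge0$ satisfy $\theta\le C\omega$. Then (a), and hence (b), holds for $\theta-C\psi\omega$.

Theorem 2 is a quantitative form of Bloch's principle that statements about entire curves have finite counterparts. Compared with Theorem 1 it has three limitations: it loses $\eps A(f)$, its constants $\delta,h$ are not effective, and the coefficient of $\chi_-$ is not sharp.

\section{Proof of the theorem}

We tile almost all the area of a hypothetical counterexample by discs that resemble large discs of entire curves. The use of Besicovitch's lemma, and the need to treat both discs and annuli, come from Duval \cite{Duval}. That a typical point sees at most one point of infinite area is a version of a lemma of Benjamini and Schramm \cite{BS}. The tiling is modelled on that of Ornstein and Weiss \cite{OW}.

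We write $f^*\omega=|f'|^2dx\,dy$. Areas and lengths in the source are measured through the map, unless called Euclidean. The disc of centre $z$ and radius $r$ is $B(z,r)$, and $\Delta=B(0,1)$. Constants $C$ depend only on the fixed data and on the indicated parameters. We use three standard facts, in which $c>0$ is a fixed small constant.
\begin{enumerate}
\item[(F1)] A holomorphic map $B(0,r)\to X$ of area at most $c$ satisfies $|f'(0)|\le C/r$ \cite{AL}.
\item[(F2)] A curve with piecewise smooth boundary and area at most $c$ satisfies $A\le CL$. Indeed, holomorphic curves have bounded mean curvature in an isometric Euclidean embedding of $X$, so $A^{1/2}\le C(A+L)$ by \cite{Allard}.
\item[(F3)] (Gromov compactness \cite{AL,IS}.) Holomorphic maps of locally bounded area, defined on discs exhausting $\C$, have a subsequence converging to an entire curve off a discrete set. A finite tree of holomorphic spheres is attached at each point of this set, and no area is lost in the nodes.
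\end{enumerate}

For a nonconstant entire curve, let $A(t)$ and $L(t)$ refer to the disc $|z|\le t$. Then $L(t)^2\le2\pi tA'(t)$. Outside a set of finite logarithmic measure, this gives
\begin{equation}\label{LA}
L(r)=o(A(r)),\qquad \int_1^rL(t)\frac{dt}t=o(T(r)).
\end{equation}
The first estimate follows from $\int^\infty A'/A^2<\infty$. For the second, the square of the integral is at most $2\pi T(r)\log(A(r)/A(1))$, and $A(r)=rT'(r)\le T(r)^2$ outside such a set. Now $n_\delta(g|_{|z|\le t})\le n(t)$. So applying (b) to the discs $|z|\le t$ gives the last assertion of the theorem and, after integration, (a). From now on we assume (a).

\medskip
\emph{It suffices to prove (b) for maps holomorphic near $\overline\Delta$.} Assume this case. It extends to discs with piecewise smooth boundary, by exhaustion through a Riemann map. It extends to the sphere, by removing a shrinking disc.

If $\chi(\Sigma)<0$, give $\Sigma$ its hyperbolic metric with geodesic boundary, of area $v=2\pi\chi_-(\Sigma)$. If $\chi(\Sigma)=0$, give it a flat metric with geodesic boundary and arbitrarily small area $v$. The universal cover $\widetilde\Sigma$ is a convex subset of the hyperbolic or Euclidean plane. Intersect it with the closed unit ball centred at a point $x$ of that plane, and apply the disc inequality to the lift of $f$ on this convex set. Each island of the lift projects homeomorphically onto an island of $f$, because the deck group is discrete and has no torsion.

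Mark one point in each island of $f$, and integrate over $x$ in a fundamental domain of the deck group in the plane. Every invariant measure then contributes its mass on $\Sigma$ times the area of the unit ball. The arcs of unit circles contribute a constant times $\int_\Sigma|df|\le\sqrt{vA(f)}$. Thus
$$\int_\Sigma f^*\theta\le n_\delta(f)+\eps A(f)+hL(f)+Ch\sqrt{vA(f)},$$
which gives (b) with $2\eps$ and a larger $h$.

\medskip
Suppose then that the disc case fails. There are $\eps>0$ and maps $f_k$, holomorphic near $\overline\Delta$, with area $A_k$ and boundary length $L_k$, such that
\begin{equation}\label{contra}
\int_\Delta f_k^*\theta>n_{1/k}(f_k)+2\eps A_k+kL_k .
\end{equation}
In particular $L_k=o(A_k)$ and $n_{1/k}(f_k)\le CA_k$. Since $\min(\kappa,em)\le e\min(\kappa,m)$, a covering of degree $N$, ramified or not, multiplies the island count by at most $N$. Replacing $f_k(z)$ by $f_k(z^N)$, we may therefore assume that $A_k\to\infty$.

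Let $\mu=\mu_k$ be the area measure of $f_k$, extended by zero to $\C$. For $0<M<A_k$, let $\rho_M(z)$ be the least radius $r$ with $\mu(B(z,r))=M$. This function is positive and $1$-Lipschitz. Put $\rho=\rho_c$.

\medskip
\emph{Typical points.} We choose points at random according to $\mu_k/A_k$. A sequence of measurable functions $\varphi_k\ge0$ is \emph{tight} if $\limsup_k\Prob(\varphi_k>M)\to0$ as $M\to\infty$.

Suppose given countably many tight sequences $\varphi^{(i)}$ and sets $E_k$ of probability at least $\tau>0$. Then there are $z_k\in E_k$ along which every $\varphi^{(i)}$ is eventually bounded. To see this, choose $M_i$ with $\limsup_k\Prob(\varphi_k^{(i)}>M_i)<2^{-i}\tau$, and impose at step $k$ a slowly growing number of the conditions $\varphi^{(i)}_k\le M_i$. In the same way $z_k$ can eventually avoid countably many sequences of events whose probability tends to $0$. We call $(z_k)$ \emph{typical} if it does both for the countable list of functions and events that appear below. All this is unaffected by passing to a subsequence.

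We will use several times that short curves are not seen from typical points:
\begin{enumerate}
\item[(S)] Let $\Gamma_k$ be a finite union of circular arcs of length $o(A_k)$. At typical points, for every $R\geq1$, the length of
$\{\zeta\in\Gamma_k:\ |\zeta-z_k|\le R\rho(z_k)\le R^2\rho(\zeta)\}$
tends to $0$.
\end{enumerate}
Indeed, fix $\zeta$. The points $z$ satisfying these two inequalities lie within $R^2\rho(\zeta)$ of $\zeta$, and have $\rho(z)\ge\rho(\zeta)/(R+1)$. So they are covered by $C(R)$ discs of mass $c$. By Fubini's theorem the expected length is at most $C(R)\,o(A_k)/A_k$.

These definitions and (S) apply equally to any sequence of holomorphic maps on bounded plane open sets whose areas are finite and tend to infinity.

\medskip
After extracting a subsequence, the following three properties hold.
\begin{enumerate}
\item There are finite sets $P_k$ with $\#P_k=o(A_k)$, and at most $2\#P_k$ disjoint round annuli, centred on $P_k$ and disjoint from it, with the following behaviour. Take $(z_k)$ typical, use the coordinate $w=(z-z_k)/\rho(z_k)$, and write $F_k$ for $f_k$ in this coordinate. After extraction:
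\begin{enumerate}
\item[(i)] Either $P_k$ leaves every compact set, and we put $p=\infty$; or $z_k$ lies in one of the annuli, whose centre tends to some $p\in\C^*$ and whose radii tend to $0$ and $\infty$.
\item[(ii)] The domains of the $F_k$ exhaust $\C$. The $F_k$ have locally bounded area on $\C\setminus\{p\}$. They converge locally uniformly to a nonconstant map off a closed discrete subset of $\C\setminus\{p\}$ not containing $0$.
\end{enumerate}

\item There are bounded open sets $U_k\subset\C$ and holomorphic maps $\pi_k:U_k\to\Delta$, unramified coverings of degree $k$ over open sets of full measure, with the following behaviour. Take $(\zeta_k)$ typical for $f_k\circ\pi_k$. After extraction, there are $\sigma_k\in\C^*$ such that the maps
$$G_k(w)=f_k\circ\pi_k(\zeta_k+\sigma_kw)$$
are defined on discs exhausting $\C$ and have locally bounded area. They converge locally uniformly to a nonconstant map off a closed discrete set not containing $0$.

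\item Call a closed round disc of $U_k$ \emph{$h$-good} if the restriction $u$ of $f_k\circ\pi_k$ to it satisfies
$$\int u^*\theta+hL(u)<n_{1/k}(u)+\eps A(u).$$
Fix $h>0$. Along any subsequence, let $\mathcal B_k$ be finite families of disjoint closed discs of $U_k$, with total boundary length $o(kA_k)$. With probability tending to $1$, a point of $U_k$ lies in a disc of $\mathcal B_k$, or is the centre of an $h$-good disc whose boundary meets no boundary circle of $\mathcal B_k$.
\end{enumerate}

We first deduce Theorem 2, and then prove the properties.

\medskip
The total area of $U_k$ is $kA_k$. An island inside a disc of $U_k$ covers an island of $f_k$. So disjoint discs of $U_k$ have total island count at most $k\,n_{1/k}(f_k)$. Consequently, disjoint $h$-good discs have total boundary length at most $CkA_k/h$.

Let $a(h)$ be the upper limit in $k$ of the supremum of the proportions of area covered by finite families of disjoint $h$-good discs. It decreases to a limit $a$ as $h\to\infty$. Along a subsequence, choose families $\mathcal B_k$ of disjoint $h_k$-good discs, with $h_k\to\infty$, covering a proportion that tends to $a$. Their boundary length is $o(kA_k)$, so property 3 applies for each fixed $h$.

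By Besicovitch's covering lemma, finitely many disjoint discs among those given by property 3 cover a proportion at least $\beta(1-a)-o(1)$ of the area outside $\mathcal B_k$. This proportion is relative to $kA_k$, and $\beta>0$ is an absolute constant. The centres of the new discs lie outside the old ones, and new and old circles are disjoint. Hence each old disc is contained in a new one or is disjoint from all of them. Discarding the old discs of the first kind leaves a disjoint family of $h$-good discs. Thus $a(h)\ge a+\beta(1-a)$. Letting $h\to\infty$ gives $a=1$.

The families $\mathcal B_k$ therefore cover all but $o(kA_k)$ of the area. Summing their defining inequalities gives
$$k\int_\Delta f_k^*\theta\le k\,n_{1/k}(f_k)+\eps kA_k+o(kA_k).$$
This contradicts \eqref{contra} and proves the theorem.

\begin{proof}[Proof of property 1]
\emph{Punctures.} Given $M$, choose successively discs $B(z,\rho_M(z))$, each of least radius among those disjoint from the previous ones. This stops after at most $A_k/M$ steps. Let $P(M)$ be the set of centres, with one point added if there is only one. Every disc $B(z,\rho_M(z))$ meets a chosen disc of no greater radius. Hence
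\begin{equation}\label{net}
\#P(M)\le A_k/M+1,\qquad \dist(z,P(M))\le2\rho_M(z).
\end{equation}

\emph{Annuli.} Let $P$ be a finite set with at least two points, and let $d=\dist(\cdot,P)$. For nonempty $Q\subset P$, put $\gamma(Q)=\dist(Q,P\setminus Q)$, with $\gamma(P)=\infty$. Call $Q$ a cluster if $100\diam Q<\gamma(Q)$. Two clusters are nested or disjoint, so there are at most $2\#P$ of them. For each cluster choose $p_Q\in Q$, and form the annulus
$$10\diam Q<|z-p_Q|<\gamma(Q)/10 .$$
On it we have $0.9|z-p_Q|\le d(z)\le|z-p_Q|$ and $Q=P\cap B(z,2d(z))$. So these annuli avoid $P$ and are disjoint.

Let $z\notin P$ lie in none of them, and let $p'$ be a nearest point of $P$. Some $p''\in P$ satisfies $d(z)/100\le|p'-p''|\le100d(z)$. Otherwise $P\cap B(p',d(z)/100)$ would be a cluster whose annulus contains $z$. By comparison with $\C\setminus\{p',p''\}$, the Poincar\'e density of $\C\setminus P$ at $z$ is at least $1/(Cd(z))$. The Poincar\'e area is $2\pi(\#P-1)$. Hence the integral of $d^{-2}dx\,dy$ outside the annuli is at most $C\#P$.

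Now subdivide the annuli by concentric circles, possibly none, into $J$ annuli in all. For $K\ge2$, say that $z$ is \emph{$K$-deep} if one of them, with centre $p'$ and radii $r<R$, satisfies $Kr<|z-p'|<R/K$. The integral of $d^{-2}dx\,dy$ over the points that are not $K$-deep is at most $C(\#P+J\log K)$.

Let $0<b\le1/2$. Let $E\subset\Delta$ consist of points $z$ that are not $K$-deep and satisfy $\mu(B(z,b\,d(z)))\le m$. Then
\begin{equation}\label{count}
\mu(E)\le C(K,b)(\#P+J)\,m .
\end{equation}
Indeed, Vitali's lemma covers $E\setminus P$ by discs $B(z_i,b\,d(z_i))$, with $z_i\in E$, such that the discs five times smaller are disjoint. These smaller discs contain no $2K$-deep point, and each contributes at least $b^2/C$ to the integral of $d^{-2}$. This bounds their number.

\medskip
\emph{Little area lies in necks.} Take $P=P(c)$, so that $d\le2\rho$. Subdivide its annuli into $J\le CA_k$ annuli of mass at most $c$. Consider one with radii $r<R$ that has $K$-deep points. By the length--area inequality, each of its two end collars, of ratio $K$, contains a concentric circle whose part in $\Delta$ has length at most $C/\sqrt{\log K}$. If $r=0$ or $R=\infty$, take instead a very small or a very large circle.

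Apply (F2) to the part of $\Delta$ between these two circles, and sum over the annuli. The $K$-deep points have mass at most $CA_k/\sqrt{\log K}+CL_k$. For the other points use \eqref{count} with $b=1/10$. We obtain
$$\Prob\big(\mu(B(z,\rho(z)/5))<\eta\big)\le\frac C{\sqrt{\log K}}+\frac{CL_k}{A_k}+C(K)\eta .$$
So $1/\mu(B(z,\rho(z)/5))$ is tight, and at typical points
\begin{equation}\label{mass}
\liminf_k\ \mu_k\big(B(z_k,\rho(z_k)/5)\big)>0 .
\end{equation}

\emph{At most one point has infinite area.} Consider the countably many functions
$$\varphi(z)=\mu\big(B(z+x\rho(z),\,y\rho(z))\big),\qquad x\in\mathbb Q+i\mathbb Q,\quad y\in\mathbb Q_{>0}.$$
Extract a subsequence along which the law of each converges to a measure $\lambda$ on $[0,\infty]$. For fixed $M<M'<\infty$ we have $\limsup_k\Prob(M\le\varphi\le M')\le\lambda([M,\infty))$. The right side tends to $0$ as $M\to\infty$. By a diagonal choice, there are $M_k\to\infty$, with $M_k\le\sqrt{A_k}$, such that all the sequences $\varphi\mathbf 1_{\{\varphi\le M_k\}}$ are tight.

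Put $P_k=P(M_k)$, so that $\#P_k=o(A_k)$. From now on use its distance function $d$ and its annuli, without subdivision. Fix $K$. By \eqref{count} with $b=1/(2K)$ and $m=c$, the points that are not $K$-deep and satisfy $d\le K\rho$ have mass $o(A_k)$. The points with $d\le\rho/2$ lie in the closed discs of radius $\rho(p')$ about the points $p'\in P_k$, so they too have mass $o(A_k)$.

At typical points, extract so that $d(z_k)/\rho(z_k)$ has a limit in $[1/2,\infty]$. If the limit is finite, $z_k$ is eventually $K$-deep for every $K$. This proves (i), with $|p|\ge1/2$.

In the coordinate $w$, the set $P_k$ leaves every compact subset of $\C\setminus\{p\}$. So each point of $\C\setminus\{p\}$ lies in a rational disc whose closed double eventually avoids $P_k$. By \eqref{net} this disc has mass less than $M_k$. By tightness its mass is then bounded. Thus the areas are locally bounded on $\C\setminus\{p\}$.

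\medskip
\emph{The limit is not constant.} After extraction, the $1$-Lipschitz functions $\rho(z_k+\rho(z_k)w)/\rho(z_k)$ converge. Each zero of the limit in $\C\setminus\{p\}$ is a point where mass at least $c$ concentrates, so these zeros are discrete there. Let $Y$ be the set of these zeros, together with $p$ if $p$ is finite. It is closed and countable, and it misses $B(0,1/2)$.

The rescaled unit discs $\Delta_k$ contain $0$, and are not contained in $B(0,1)$ since $A_k>c$. So we may assume that they converge to a set $H$ which is the plane, a closed half-plane or a closed disc. By (F1), after extraction, $F_k$ converges locally uniformly to a holomorphic map $g$ on the connected set $\Int H\setminus Y$. By (S), the length of $\partial\Delta_k$ in any compact subset of $\C\setminus Y$ tends to $0$.

Suppose that $g$ is constant. Extend $|F_k'|$ by zero outside $\Delta_k$. On $B(0,1/2)$ it is bounded in $L^2$ and tends to $0$ almost everywhere, so it tends to $0$ in $L^1$. Hence there are circles $|w|=t_k$, with $1/5<t_k<2/5$, whose parts in $\Delta_k$ have length tending to $0$. Applying (F2) to $\Delta_k\cap B(0,t_k)$ contradicts \eqref{mass}.

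\medskip
\emph{The boundary is not seen.} Suppose that $H\ne\C$. Take a small disc $V$ centred on $\partial H$ whose closure misses $Y$. The arc $\gamma_k=V\cap\partial\Delta_k$ has length tending to $0$. After extraction, its image therefore shrinks to a point $x\in X$.

Choose $u:X\to[-\infty,0]$, smooth off $x$, and equal near $x$ to the logarithm of the norm in a chart centred at $x$. Then $i\partial\bar\partial u\ge-C\omega$. Let $\nu_k(w)$ be the harmonic measure of $\gamma_k$ in $V\cap\Delta_k$. The Green function of this domain is at most $\log(\diam V/|w-\zeta|)$. The maximum principle gives, for $w\in V\cap\Int H$ and $k$ large,
$$u(F_k(w))\le\nu_k(w)\sup_{\gamma_k}u\circ F_k+C\int_{V\cap\Delta_k}\log\frac{\diam V}{|w-\zeta|}\,F_k^*\omega(\zeta).$$
Here $\nu_k(w)$ is bounded below and the supremum tends to $-\infty$. The integral is bounded, because the mass on $V$ is bounded and the density is bounded near $w$. Thus $g=x$ on an open set, so $g$ is constant, which we have excluded. Hence $H=\C$, and (ii) follows.
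\end{proof}

\begin{proof}[Proof of property 2]
We unroll the annuli of property 1. Keep those whose radii satisfy $R\ge8r$. Trim each of them along concentric circles with radii in $(r,2r)$ and $(R/2,R)$, leaving untouched an end with $r=0$ or $R=\infty$. By the length--area inequality, we can choose the circles so that their parts in $\Delta$ have length at most $C$ times the square root of the mass of the annulus. Their total length is then at most $C\sqrt{\#P_k\,A_k}=o(A_k)$.

Let $W$ be $\Delta$ minus the closures of the trimmed annuli. Define $U_k$ as the disjoint union of the following plane sets, translated apart:
\begin{itemize}
\item $k$ copies of $W$, on which $\pi_k$ is the identity;
\item for each trimmed annulus $W'$ with centre $p'$, the preimage of $W'\cap\Delta$ under the map $\pi_k(\zeta)=p'+\zeta^k$.
\end{itemize}
The map $\pi_k$ sends the normalized area measure of $U_k$ to that of $\Delta$. So the projection $z_k$ of a typical $\zeta_k$ can be taken typical.

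We claim that, in the coordinate $w$ of property 1, each compact subset of $\C\setminus\{p\}$ eventually lies in the same piece as $z_k$. If $p$ is finite, this follows from (i), and the piece is a trimmed annulus. If $p=\infty$, the centres of the trimming circles tend to infinity. Circles meeting a fixed compact set would then have a subsequence converging to a line. This line contains a point of locally uniform convergence at which $g'\ne0$. Near that point the length of the circles stays bounded below, contradicting (S). This proves the claim.

If $z_k\in W$ along a subsequence, then $p=\infty$ and we take $\sigma_k=\rho(z_k)$. Otherwise let $p_k$ be the centre of the annulus containing $z_k$. In the untranslated coordinate of the corresponding piece, put
$$\alpha_k=\frac{\rho(z_k)}{z_k-p_k},\qquad\sigma_k=\frac{\alpha_k\zeta_k}k .$$
Then $\alpha_k\to\alpha=-1/p$, with $\alpha=0$ if $p=\infty$. We have $G_k=F_k\circ\phi_k$, where
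$$\phi_k(w)=\frac{(1+\alpha_kw/k)^k-1}{\alpha_k}\ \longrightarrow\ \frac{e^{\alpha w}-1}{\alpha}$$
locally uniformly, the limit being $w$ when $\alpha=0$. This limit is a universal covering of $\C\setminus\{p\}$ and fixes $0$. The property now follows from the claim and from (ii).
\end{proof}

\begin{proof}[Proof of property 3]
Goodness is an open condition on a disc, so the event in question is measurable. Suppose that its complement has probability bounded below along a subsequence. Choose typical points $\zeta_k$ in this complement, and form the maps $G_k$ of property 2. By (F3) we may assume that they converge to a nonconstant entire curve $G$, with trees of spheres attached along a discrete set. We construct an $h$-good disc centred at $\zeta_k$ whose boundary avoids the circles of $\mathcal B_k$. This will be a contradiction.

\medskip
\emph{Choice of the radius.} For the curve $G$, put
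$$\Phi(t)=\int_{|w|<t}G^*\theta+hL(t)-n(t)-\eps A(t).$$
By (a) with $\eta=\eps/2$ and by \eqref{LA}, we have $\int_1^r\Phi(t)\,dt/t<0$ for some $r>1$. Off a discrete set, $\Phi$ is continuous. So $\Phi<0$ on a compact interval $I$ of positive length. We may assume that the annulus $|w|\in I$ contains no attaching point, no zero of $G'$, and no isolated zero of any $s_j\circ G$.

Let $\rho$ now refer to the area measure of $U_k$. By (F1), $G$ has area greater than $c$. Also, $G_k$ converges uniformly near $0$ and near the annulus $|w|\in I$. Hence $\rho(\zeta_k)$ is comparable with $|\sigma_k|$, and $\rho/|\sigma_k|$ is bounded below on this annulus. By (S), the length of the circles of $\mathcal B_k$ in the annulus tends to $0$. So does their Euclidean length in the coordinate $w$, since $|G_k'|$ is bounded below there. Some circle $|w|=t_k$, with $t_k\in I$, therefore avoids them all.

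Extract so that $t_k\to t$, and let $u_k$ be the restriction of $G_k$ to $|w|\le t_k$. Then $L(u_k)\to L(t)$. The integrals of $\omega$ and $\theta$ over $u_k$ converge to their integrals over the nodal curve formed by the disc $|w|\le t$ and its spheres.

\medskip
\emph{The spheres.} Root the nodal curve at the disc. Each nonconstant sphere, with the node leading to the root removed, is an entire curve $b$. Let $n_b$ be its total truncated count. Its functions $T_\theta$, $T$ and $N$, divided by $\log r$, tend to $\int b^*\theta$, $\int b^*\omega$ and $n_b$. So (a) gives
\begin{equation}\label{sphere}
\int b^*\theta\le n_b .
\end{equation}

\emph{The islands.} We claim that
\begin{equation}\label{isl}
\liminf_k\ n_{1/k}(u_k)\ge n(t)+\sum_b n_b .
\end{equation}
Fix $j$. Let $x$ be a zero of $s_j$, of order $m$, counted on the right side. It lies on a component not mapped into $D_j$, and it is not the node leading from this component to the root.

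If $x$ is not a node, take a small disc around it. If it is a node, add two things to this disc. First add the largest connected subtree $\mathcal T$ attached at $x$ whose components are all mapped into $D_j$; it may be empty. Then add a small disc around the entering node of each component immediately beyond $\mathcal T$, or immediately beyond $x$ if $\mathcal T$ is empty.

In both cases we get a region of the nodal curve, bounded by circles on which $s_j$ does not vanish. For fixed $j$, the regions belonging to different points $x$ are disjoint when the discs are small. They correspond to disjoint regions $\Omega_{x,k}$ in the domain of $u_k$, on whose boundaries $|s_j\circ u_k|$ is bounded below independently of $k$.

By the Poincar\'e--Lelong formula, the number of zeros of $s_j\circ u_k$ in $\Omega_{x,k}$ is the integral of a Chern form plus a boundary integral. Both pass to the limit. For large $k$ this number therefore equals
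$$m+\deg\big(\mathcal O(D_j)|_{\mathcal T}\big)+(\text{sum of the orders of }s_j\text{ at the entering nodes}).$$
By our assumption on $D_j$, it is at least $m$. For large $k$, every component of $\{|s_j\circ u_k|<1/k\}$ that meets $\Omega_{x,k}$ is relatively compact in it, and so is an island. These islands have total multiplicity at least $m$. They thus contribute at least $\min(\kappa,m)$ to $n_{1/k}(u_k)$. Summing over $x$ and $j$ proves \eqref{isl}.

\medskip
Combining \eqref{sphere} and \eqref{isl}, we obtain
$$\limsup_k\Big(\int u_k^*\theta+hL(u_k)-n_{1/k}(u_k)-\eps A(u_k)\Big)\le\Phi(t)<0 .$$
The disc of centre $\zeta_k$ and radius $t_k|\sigma_k|$ is therefore $h$-good for large $k$, and its boundary avoids the circles of $\mathcal B_k$. This is the required contradiction.
\end{proof}

\end{document}
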